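\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\sG}{\mathsf G}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
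\title[Mobility edges of random band matrices]{Mobility edges of one-dimensional random band matrices with growing bandwidth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be an infinite block random band matrix on the half-line whose bandwidth $W(x)$ grows like a power of the position $x$. The entries are real ($\beta=1$) or complex ($\beta=2$), and need not be Gaussian. We prove that the spectrum of $H$ in $[-2,2]$ is purely absolutely continuous if $\sum_xW(x)^{-2}<\infty$, and purely singular otherwise. When $x/W(x)^2\to\tau\in(0,2\beta/3)$, there are mobility edges at $\pm\sqrt{4-6\tau/\beta}$. They separate power-law localized eigenfunctions from singular continuous spectrum, and we compute the decay exponents and the local dimension of the spectral measures exactly. The crossover of band matrices at $W^2\asymp N$ thus becomes a spectral transition of a single operator. The main technical input is that the Green's function with an absorbing boundary evolves, as blocks are added, like a hyperbolic Brownian motion whose time is the electrical resistance of the variance profile.
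\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Random band matrices were put forward by Casati, Molinari and Izrailev \cite{CMI} and by Fyodorov and Mirlin \cite{FM} as a tractable setting for the study of localization. For an $N\times N$ matrix of bandwidth $W$, these works predict that the bulk of the spectrum is governed by the ratio $N/W^2$. Small values should give extended eigenvectors and random matrix statistics. Large values should give localized eigenvectors and Poisson statistics.

This crossover often serves as a substitute for the Anderson transition \cite{And}. The latter, however, concerns one operator in infinite volume, whose spectral type changes at a sharp energy called the mobility edge. According to scaling theory \cite{AALR}, extended states require dimension greater than two, which is also the condition for classical diffusion to be transient. Mobility edges have been established for tree-like models \cite{ABL,AL}. On $\Z^d$, recent preprints obtain an interval of absolutely continuous spectrum at weak disorder for $d\ge3$ \cite{OA1} and pure point spectrum for $d=2$ \cite{OA2}. A band matrix of fixed width on the infinite line is localized at all energies and has no mobility edge.

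For finite band matrices, the predicted picture is now largely rigorous. Yau and Yin \cite{YY} and Erd\H os and Riabov \cite{ER} proved delocalization and bulk universality for $W\ge N^{1/2+\eps}$. After the works \cite{Sch,PSSS,CS,CPSS}, Drogin \cite{Dro} proved localization on the scale $W^2$; see \cite{Yin} for the block Anderson model. Fan and Zou \cite{FZ}, whose paper is our starting point, obtained Poisson statistics for real Gaussian block matrices with $W^2\log N\ll N$. Ghosal and Remy \cite{GR} constructed the joint limit of eigenvalues and eigenvector profiles for complex Gaussian block matrices with $N/W^2\to\tau$. Their limit interpolates between the sine and Poisson processes as $\tau$ runs from $0$ to $\infty$. None of these results exhibits continuous spectrum or a critical energy.

The closest precedents for our results are one-channel models. A random potential on the half-line that decays like $x^{-1/2}$ produces a transition between pure point and singular continuous spectrum, found by Delyon, Simon and Souillard \cite{DSS} and described exactly by Kiselev, Last and Simon \cite{KLS}. Sadel \cite{Sad} found a similar phase diagram for the Anderson model on antitrees with growing shells. There, neighboring shells are coupled by matrices of rank one. In each of these works the analysis rests on $2\times2$ transfer matrices that are small perturbations of rotations.

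In this paper, we let the bandwidth depend on the position and determine the spectral type of the resulting operator. Absolutely continuous spectrum occurs exactly when the random walk defined by the variance profile is transient (Theorem \ref{thm:ac}). At the critical growth $W(x)^2\sim x/\tau$, we find the mobility edges and the exponents on both sides of them (Theorem \ref{thm:edge}). The answers depend on the law of the entries only through the symmetry class. In contrast to the one-channel models, the number of channels is unbounded, the couplings have full rank, and there is no free operator to perturb around.

\subsection{Main ideas}
We cut the matrix after $n$ blocks, replace the remainder by its mean-field self-energy, and study the resulting Green's function $G_n$ at a \emph{real} energy. The proof has three steps.
\begin{enumerate}
\item Although only the last block is absorbing, the Green's function is bounded on the last \emph{two} blocks (Lemma \ref{lem:gap}). An almost bound state would have to be nearly annihilated by a rectangular random matrix. Adding one block can therefore be analyzed by elementary concentration and integration by parts.
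\item A contraction argument shows that the entries of $G_n$ are almost conformal martingales. Ward's identity then gives their variance, including its constant (Proposition \ref{prop:inc}). In particular, $\im(G_n)_{yy}$ behaves like a geometric Brownian motion at time $\sum_{k\le n}W_k^{-1}$, where $W_k$ is the size of the $k$-th block.
\item Subharmonicity and spectral averaging turn these fixed-energy estimates into statements about spectral measures.
\end{enumerate}
Hyperbolic Brownian motion is a classical description of disordered wires \cite{GV,Dor,MPK}, and the diffusion of \cite{Dor,MPK} also underlies \cite{GR}. Our martingale is analogous to that of Sabot and Zeng \cite{SZ} for the vertex reinforced jump process. The last step follows Simon and Wolff \cite{SW} and uses ideas from \cite{DJLS,KL}. As in \cite{FZ}, we leave the real axis by means of the two-constants theorem. No earlier localization or delocalization theorem is used.

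\medskip
\paragraph{\bf Organization.} Section \ref{sec:model} contains the model and the theorems. Section \ref{sec:prelim} develops the estimates at a fixed energy, and Section \ref{sec:proof} deduces the theorems from them. Section \ref{sec:open} lists some remaining questions.

\subsection{Model and main results}\label{sec:model}
Let $(W_n)_{n\ge1}$ be positive integers such that
\begin{equation}\label{eq:W}
W_{n+1}/W_n\to1,\qquad \log W_n/\log n\to\alpha\in(0,\infty).
\end{equation}
Put $N_n=W_1+\dots+W_n$, and divide $\Z_+=\{1,2,\dots\}$ into the blocks $I_n=\{N_{n-1}+1,\dots,N_n\}$. The bandwidth at $x\in I_n$ is $W(x):=W_n=x^{\alpha/(1+\alpha)+o(1)}$. Set
\[
s_n=\frac1{3\max(W_n,W_{n+1})},\qquad b_n=s_nW_{n+1},\qquad c_n=s_{n-1}W_{n-1},\qquad a_n=1-b_n-c_n,
\]
with $c_1=0$. Then $a_n\ge1/3$, and $a_n,b_n,c_n\to1/3$.

\begin{definition}[Band matrices with growing bandwidth]\label{def:model}
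Let $S_{xy}=a_n/W_n$ for $x,y\in I_n$, let $S_{xy}=S_{yx}=s_n$ for $x\in I_n$, $y\in I_{n+1}$, and let $S_{xy}=0$ otherwise. Let $\nu$ be a symmetric law on $\R$ with variance one and bounded density, which satisfies a Poincar\'e inequality $\operatorname{Var}_\nu F\le C\int|F'|^2\,\mathrm d\nu$. Let $\xi_{xy},\xi'_{xy}$, $x\le y$, be independent with law $\nu$. We define $H=H^*$ on $\ell^2(\Z_+)$ by $H_{xx}=\sqrt{S_{xx}}\,\xi_{xx}$ and, for $x<y$,
\[
H_{xy}=\sqrt{S_{xy}}\,\xi_{xy}\quad(\beta=1),\qquad H_{xy}=\sqrt{S_{xy}/2}\,(\xi_{xy}+\ii\xi'_{xy})\quad(\beta=2).
\]
\end{definition}

Every symmetric log-concave law of variance one is allowed, for instance the Gaussian and uniform laws. We have $\sum_yS_{xy}=1$. For constant $W_n$, the profile would be that of \cite{YY,FZ}, apart from the boundary condition. Writing $P_n$ for the projection onto $I_n$,
\[
H=\begin{pmatrix}A_1&B_1&&\\B_1^*&A_2&B_2&\\&B_2^*&A_3&\ddots\\&&\ddots&\ddots\end{pmatrix},\qquad A_n=P_nHP_n,\quad B_n=P_nHP_{n+1}.
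\]
Almost surely $H$ is bounded and has essential spectrum $[-2,2]$; see Lemma \ref{lem:ess}. Let $\mu_y$ be the spectral measure of $\delta_y$, and define
\[
R_n:=\sum_{k\le n}\frac1{W_k}=\sum_{x\le N_n}\frac1{W(x)^2},\qquad \chi(E):=\frac6{\beta(4-E^2)}.
\]
In the network with conductances $S_{xy}$, the resistance between $I_1$ and $I_{n+1}$ is comparable to $R_n$. Thus the Markov chain $S$ is transient if and only if $R_\infty<\infty$.

\begin{theorem}[Absolutely continuous spectrum]\label{thm:ac}
Let $H$ be as in Definition \ref{def:model}. If $R_\infty<\infty$, then almost surely the spectrum of $H$ in $[-2,2]$ is purely absolutely continuous, with infinite multiplicity at almost every energy. If $R_\infty=\infty$, then almost surely $H$ has no absolutely continuous spectrum.
\end{theorem}

\begin{theorem}[Mobility edges]\label{thm:edge}
Suppose that $R_\infty=\infty$ and $R_n/\log N_n\to\tau\in[0,\infty]$. (The second condition holds if $N_n/W_n^2\to\tau$.) Put
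\[
\theta(E):=\tau\chi(E),\qquad E_c:=\sqrt{(4-6\tau/\beta)_+}.
\]
Then the following hold almost surely.
\begin{enumerate}
\item[(i)] The spectrum in $(-E_c,E_c)$ is purely singular continuous. For every $y$ and $\mu_y$-almost every $E$ in this interval,
\begin{equation}\label{eq:dim}
\lim_{\eta\downarrow0}\frac{\log\mu_y([E-\eta,E+\eta])}{\log\eta}=1-\theta(E)=\frac{E_c^2-E^2}{4-E^2}.
\end{equation}
\item[(ii)] The spectrum outside $(-E_c,E_c)$ is pure point and simple. Every eigenfunction $\varphi$ whose eigenvalue satisfies $E_c<|E|<2$ obeys
\begin{equation}\label{eq:decay}
\sum_{x>N_n}|\varphi(x)|^2=N_n\exp\bigl(-(\chi(E)+o(1))R_n\bigr).
\end{equation}
For $\tau<\infty$, the right-hand side is $N_n^{1-\theta(E)+o(1)}$.
\end{enumerate}
\end{theorem}

\begin{remark}
Take $W_n=\lceil\lambda n^{d-1}\rceil$ with real $d>1$, so that the blocks grow like spheres in dimension $d$. The spectrum in $[-2,2]$ is pure point for $d<2$ and absolutely continuous for $d>2$. For $d=2$ we have $\tau=1/(2\lambda)$. The spectrum is then pure point if $\lambda\le3/(4\beta)$, and otherwise has mobility edges at $\pm\sqrt{4-3/(\beta\lambda)}$. For $W_n\sim n\log n$, it is singular continuous of dimension one throughout $(-2,2)$.
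\end{remark}

\section{Preliminaries}\label{sec:prelim}

We abbreviate $W=W_n$ and assume throughout that block indices are large. Events indexed by $n$ hold \emph{with overwhelming probability} (w.o.p.) if they fail with probability $O(n^{-D})$ for every $D$, uniformly in the site indices involved. We write $X\prec Z$, or $X=O_\prec(Z)$, if $|X|\le n^\eps Z$ w.o.p.\ for every $\eps>0$. By \eqref{eq:W}, union bounds over sites in $[1,N_n]$ are harmless.

Let $H_n$ be the restriction of $H$ to $[1,N_n]$, let $\cF_n=\sigma(H_n)$, and let $\E_n=\E[\,\cdot\mid\cF_n]$. For an $\cF_n$-measurable $Z$, we say that $X=O_*(Z)$ on an event of $\cF_n$ if, on that event,
\[
\|X\|_p:=(\E_n|X|^p)^{1/p}\le C_pZ\qquad\text{for all }p\ge2\text{ and }n\ge n_0(p).
\]
Inner products are linear in the second argument.

\subsection{A priori estimates}
The Poincar\'e inequality tensorizes and extends to $L^p$. Hence, for a function of the variables $\xi,\xi'$ in $A_{n+1}$ and $B_n$,
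\begin{equation}\label{eq:poinc}
\|F-\E_nF\|_p\le C_p\||\nabla F|\|_p.
\end{equation}
It also implies that $\nu$ has exponential tails. The norms $\|A_n\|$ and $\|B_n\|$ have bounded means. By \eqref{eq:poinc}, they have bounded moments of all orders and are $O(1)$ w.o.p.

\begin{lemma}\label{lem:ess}
Almost surely, $H$ is bounded and $\sigma_{\rm ess}(H)=[-2,2]$.
\end{lemma}

\begin{proof}
Boundedness follows from the Borel--Cantelli lemma. Fix $\ell$ and $\eps$. The restriction of $H$ to $I_{n+1}\cup\dots\cup I_{n+\ell}$ has dimension $O(W)$ and variances $O(W^{-1})$ with row sums at most one. By the F\"uredi--Koml\'os moment method, its norm is at most $2+\eps$ w.o.p.; see \cite[Section 7]{EYY}. Average over the $\ell$ ways of cutting the chain into runs of $\ell$ blocks. This gives $|\ip f{Hf}|\le(2+\eps+C/\ell)\|f\|^2$ for all $f$ supported far enough from the origin, so $\sigma_{\rm ess}(H)\subseteq[-2,2]$. Conversely, Wigner's moment computation shows that $W_n^{-1}\sum_{x\in I_n}\mu_x$ converges in probability to the semicircle law. The spectral projection of every open subinterval of $[-2,2]$ therefore has infinite rank.
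\end{proof}

For the rest of Section \ref{sec:prelim}, fix $E\in(-2,2)$. Constants may depend on $E$, $\nu$ and $(W_n)$. Let $m_{\rm sc}$ be the Stieltjes transform of the semicircle law, and put
\[
m:=m_{\rm sc}(E+\ii0)=\tfrac12\bigl(-E+\ii\sqrt{4-E^2}\bigr),\qquad\text{so that}\qquad -1/m=E+m,\quad|m|=1.
\]
Almost surely every $H_n-E$ is invertible, and so are the Hermitian Schur complements $D_1=A_1-E$ and $D_n=A_n-E-B_{n-1}^*D_{n-1}^{-1}B_{n-1}$. For $w\in\C_+$ define
\[
G_n(w):=(H_n-E-b_nwP_n)^{-1},\qquad \gamma_n(w):=W_n^{-1}\Tr P_nG_n(w),\qquad G_n:=G_n(m).
\]
Since $P_nG_n(w)P_n=(D_n-b_nw)^{-1}$, the functions $\gamma_n$ map $\C_+$ to itself. They are bounded and Lipschitz on compact sets, uniformly in $n$ and in the realization. Ward's identity reads
\begin{equation}\label{eq:ward}
\im G_n=b_n(\im m)\,G_n^*P_nG_n=b_n(\im m)\,G_nP_nG_n^*,
\end{equation}
where $\im G=(G-G^*)/2\ii$. For $f$ supported in $[1,N_n]$ and $x,y\le N_n$, set
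\[
|f|_n:=\ip f{(\im G_n)f}^{1/2},\qquad Y_n^x:=|\delta_x|_n^2=\im(G_n)_{xx},\qquad \Psi_n^{xy}:=(Y_n^xY_n^y)^{1/2}.
\]
If $f$ is supported in $I_n$, then $|f|_n\le C\|f\|$. For $w$ in a compact subset of $\C_+$, the resolvent identity and \eqref{eq:ward} give
\begin{equation}\label{eq:lead}
\|P_nG_n(w)f\|+\|P_nG_n(w)^*f\|\le C|f|_n,\qquad|\ip f{(G_n(w)-G_n)h}|\le C|w-m|\,|f|_n|h|_n.
\end{equation}
Moreover, $Y_n^x>0$ almost surely. This follows by induction from the identity $P_nG_n(w)\delta_x=-(D_n-b_nw)^{-1}B_{n-1}^*G_{n-1}(0)\delta_x$, valid for $x\le N_{n-1}$ and $w\in\{0,m\}$, because $B_{n-1}$ has a density and is independent of $\cF_{n-1}$.

\begin{lemma}[Bound on the last two blocks]\label{lem:gap}
Let $Q_n=P_n+P_{n+1}$. There are events $\Omega_n\in\cF_n$, holding w.o.p., with the following property. For each compact $\cK\subset\C_+$ there is a random variable $K\ge1$, with $K=O_*(1)$ on $\Omega_n$, such that for all $w\in\cK$ and all $f$ supported in $[1,N_n]$,
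\[
\|Q_nG_{n+1}(w)Q_n\|\le K,\qquad\|Q_nG_{n+1}(w)f\|+\|Q_nG_{n+1}(w)^*f\|\le K|f|_n.
\]
\end{lemma}

\begin{proof}
Let $V$ be the spectral subspace of $D_n$ for $[-\frac1{10},\frac1{10}]$, and let $\Omega_n=\{\dim V\le3W/4\}$. Replace $A_n$ by an independent copy $A_n'$. If $\Omega_n$ fails for both copies, then the Wigner matrix $A_n-A_n'$ has at least $W/2$ eigenvalues in $[-\frac15,\frac15]$. Its limiting semicircle law gives this interval mass less than $1/5$. By concentration of the empirical spectral measure, this event has probability $O(n^{-D})$ for every $D$. By conditional independence and Jensen's inequality, its probability is at least $\P(\Omega_n^c)^2$. So $\Omega_n$ holds w.o.p.

Work on $\Omega_n$, write $B=B_n$, and let $\sigma=\inf\{\|B^*\phi\|:\phi\in V,\ \|\phi\|=1\}$. For $\beta=1$ it suffices to consider real $\phi$. An orthogonal projection, onto one or two dimensions, of a vector with independent coordinates of bounded density has a bounded density \cite[Theorem 1.1]{RV}. Hence, for a fixed unit vector $\phi$, the coordinates of $s_n^{-1/2}B^*\phi$ are independent and have bounded densities on $\R^\beta$. It follows that $\P(\|B^*\phi\|\le2t)\le(Ct)^{\beta W_{n+1}}$. Take a $t^{9/8}$-net of the unit sphere of $V$. Since $\dim V\le\frac45W_{n+1}$, we get
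\[
\P(\sigma\le t\mid\cF_n)\le(Ct^{1/10})^{\beta W_{n+1}}+\P(\|B\|>t^{-1/8}),\qquad 0<t<1.
\]
Thus $\sigma^{-1}=O_*(1)$.

Let $G=G_{n+1}(w)$ and $\Lambda=1+\|B\|+\|A_{n+1}\|$. The matrix $Q_nGQ_n$ is the inverse of
\[
M=\begin{pmatrix}D_n&B\\B^*&A_{n+1}-E-b_{n+1}w\end{pmatrix}.
\]
Suppose that $\phi=(\phi_1,\phi_2)$ is a unit vector with $\|M\phi\|=\eps\le1$. The imaginary part of $\ip\phi{M\phi}$ gives $\|\phi_2\|\le C\sqrt\eps$. Therefore $\|D_n\phi_1\|+\|B^*\phi_1\|\le C\Lambda\sqrt\eps$. The component of $\phi_1$ orthogonal to $V$ then has norm at most $C\Lambda\sqrt\eps$, and its component in $V$ has norm at most $C\Lambda^2\sqrt\eps/\sigma$. We conclude that $\|M^{-1}\|\le C\Lambda^4(1+\sigma^{-2})$.

Finally, extending $G_nf$ by zero, we have $Gf=G_nf-G(b_nm+B^*)P_nG_nf$, and similarly for the adjoints. So $K=C\Lambda^5(1+\sigma^{-2})$ has the required properties.
\end{proof}

We next record the form of the cumulant expansion \cite{KKP} that we need. If $\xi$ has law $\nu$ and $\kappa_4=\E\xi^4-3$, then
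\[
|\E\xi F-\E F'|\le C\|F'''\|_{L^2(\nu)},\qquad\bigl|\E\xi F-\E F'-\tfrac{\kappa_4}6\E F'''\bigr|\le C\|F''''\|_{L^2(\nu)}.
\]
Indeed, the left-hand sides vanish on polynomials of degree at most two and three, respectively. Subtract such a polynomial so that all lower derivatives of $F$ have mean zero, and apply the Poincar\'e inequality repeatedly.

For $i\ne j$, let $\partial_\zeta$ be the derivative in $H$ along $\zeta\delta_i\delta_j^*+\bar\zeta\delta_j\delta_i^*$, where $\zeta=1$ if $\beta=1$ and $\zeta\in\{1,\ii\}$ if $\beta=2$. Put $\cD_{ij}=\beta^{-1}\sum_\zeta\zeta\partial_\zeta$. For an entry $H_{ij}$ of $H_{n+1}$ that does not belong to $H_n$, we obtain
\begin{equation}\label{eq:cum}
\E_nH_{ij}F=S_{ij}\E_n\cD_{ij}F+\frac{\kappa_4S_{ij}^2}{6\beta^2}\sum_\zeta\zeta\,\E_n\partial_\zeta^3F+O\Bigl(W^{-5/2}\max_\zeta\|\partial_\zeta^4F\|_2\Bigr).
\end{equation}
The sum of the last two terms is also $O(W^{-2}\max_\zeta\|\partial_\zeta^3F\|_2)$. Diagonal entries are treated in the same way. For $G=G_{n+1}(w)$,
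\begin{equation}\label{eq:der}
\cD_{ij}G_{xy}=-G_{xj}G_{iy}-\one_{\beta=1}G_{xi}G_{jy},\qquad
\cD_{ij}\overline{G_{xy}}=-\overline{G_{xi}G_{jy}}-\one_{\beta=1}\overline{G_{xj}G_{iy}}.
\end{equation}
We apply \eqref{eq:poinc} and \eqref{eq:cum} only on $\Omega_n$, and only to polynomials in the entries of $B_n$, $M^{-1}$ and their conjugates. To justify this, insert a smooth cutoff in $\|M^{-1}\|_{\rm HS}^2$ and remove it at fixed $n$ using Lemma \ref{lem:gap}.

\begin{lemma}[Adding one block]\label{lem:step}
Let $\cK\subset\C_+$ be compact, let $w\in\cK$, and put $G=G_{n+1}(w)$ and $\omega=\omega_n(w):=\E_n\gamma_{n+1}(w)$. On $\Omega_n$, the point $\omega$ lies in a deterministic compact subset of $\C_+$ that does not depend on $n$ or $w$, and
\begin{gather}
\gamma_{n+1}(w)=\omega+O_*(W^{-1}),\qquad-1/\omega=E+b_{n+1}w+a_{n+1}\omega+c_{n+1}\gamma_n(\omega)+O(W^{-1}),\label{eq:stepa}\\
\ip f{Gh}=\ip f{G_n(\omega)h}+O_*(W^{-1/2}|f|_n|h|_n),\label{eq:stepb}\\
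G_{jj'}=\omega\delta_{jj'}+O_*(W^{-1/2}),\qquad|G_{jy}|+|G_{yj}|=O_*(W^{-1/2}|\delta_y|_n).\label{eq:stepc}
\end{gather}
Here $f,h$ are $\cF_n$-measurable vectors supported in $[1,N_n]$, and $j,j'\in I_{n+1}$, $y\le N_n$.
\end{lemma}

\begin{proof}
Put $g=\gamma_{n+1}(w)$ and $\tilde g=W_n^{-1}\Tr P_nG$. The gradient of a bilinear form $\ip f{Gh}$ has norm at most $CW^{-1/2}\|Q_nG^*f\|\|Q_nGh\|$. The gradients of $g$ and $\tilde g$ have norm at most $CW^{-1}K^2$. By \eqref{eq:poinc} and Lemma \ref{lem:gap}, all fluctuations are of the claimed size, and it remains to compute conditional means. The means in \eqref{eq:stepc} are exactly $\omega\delta_{jj'}$ and $0$, because the conditional law of $H_{n+1}$ is invariant under signed permutations of $I_{n+1}$.

Average the identity $1=\sum_iH_{ji}G_{ij}-(E+b_{n+1}w)G_{jj}$ over $j\in I_{n+1}$ and apply \eqref{eq:cum}. The extra term for $\beta=1$ is at most $CW^{-2}\E_n\|Q_nGQ_n\|_{\rm HS}^2=O(W^{-1})$, and the higher-order terms are $O(W^{-1})$. Hence
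\begin{equation}\label{eq:sce0}
-1=\omega\,(E+b_{n+1}w+a_{n+1}\omega+c_{n+1}\E_n\tilde g)+O(W^{-1}).
\end{equation}
The bracket is bounded and has imaginary part at least $b_{n+1}\im w$. So $\omega$ stays in a compact subset of $\C_+$.

Now let $w'$ be an $\cF_n$-measurable point in a fixed compact subset of $\C_+$, and put $u=P_nG_n(w')^*f$ and $v=Gh$. The first $N_n$ rows of the equation for $v$ give
\[
\Delta:=\ip f{Gh}-\ip f{G_n(w')h}=-\ip u{(B_n+b_nw')v}.
\]
From here on, $i\in I_n$ and $j\in I_{n+1}$. Apply \eqref{eq:cum} and \eqref{eq:der} to $\ip u{B_nv}=\sum_{i,j}\bar u_iH_{ij}v_j$, and use $G=G^{\mathsf T}$ for $\beta=1$. For $F\in\{1,\Delta,\bar\Delta\}$ this yields
\begin{equation}\label{eq:master}
\E_n\Delta F=\E_n\Bigl[\bigl(b_n(g-w')\ip uv+\one_{\beta=1}s_n\ip u{GP_{n+1}v}\bigr)F\Bigr]-s_n\sum_{i,j}\bar u_i\,\E_n[v_j\cD_{ij}F]+\cR(F),
\end{equation}
where $\cR(F)$ collects the last two terms of \eqref{eq:cum}. In particular,
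\begin{equation}\label{eq:rem}
|\cR(F)|\le CW^{-2}\sum_{i,j,\zeta}|u_i|\,\|\partial_\zeta^3(v_jF)\|_2.
\end{equation}
Since $|\partial_\zeta^kv_j|\le C_kK^k(|v_i|+|v_j|)$, the Cauchy--Schwarz inequality gives $|\cR(1)|\le CW^{-1}|f|_n|h|_n$. Taking $w'=\omega$ and $F=1$, we find $|\E_n\Delta|\le CW^{-1}|f|_n|h|_n$, which proves \eqref{eq:stepb}. Taking also $f=h=\delta_i$ and averaging over $i$ gives $\E_n\tilde g=\gamma_n(\omega)+O(W^{-1})$. Together with \eqref{eq:sce0}, this proves \eqref{eq:stepa}.
\end{proof}

The errors in Lemma \ref{lem:step} are analytic in $w$. By Cauchy's formula, the same bounds hold for their suprema over compact sets and for their $w$-derivatives.

We call a site $x$ \emph{old at time $n$} if $x\le N_k$ for some $k\le n-\log^2n$.

\begin{lemma}[Local law at the boundary]\label{lem:local}
For $i,i'\in I_n$, and for $x,y$ old at time $n$,
\begin{gather}
\omega_n(m)-m\prec W^{-1},\qquad(G_n)_{ii'}-m\delta_{ii'}\prec W^{-1/2},\qquad(G_n)_{iy}\prec W^{-1/2}|\delta_y|_n,\label{eq:loc1}\\
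|(G_nP_nG_n)_{xy}|+|(G_nP_nG_nP_nG_n)_{xy}|\prec W^{-1/2}\Psi_n^{xy}.\label{eq:loc2}
\end{gather}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:step}, the following holds w.o.p., simultaneously for all $w$ in a given compact set. The point $g=\gamma_{n+1}(w)$ lies in a fixed compact subset of $\C_+$, and
\begin{equation}\label{eq:sce}
-1/g=E+b_{n+1}w+a_{n+1}g+c_{n+1}\gamma_n(g)+O_\prec(W^{-1}).
\end{equation}
Put $\eps_1=1-|E|/2$. Every $g\in\C_+$ satisfies $\cos\arg(mg)\le|E|/2$, and therefore
\begin{equation}\label{eq:angle}
|3/(mg)-1|\ge3/|g|-1+\eps_1.
\end{equation}

\emph{Step 1: for each $\delta>0$, $|\gamma_n(m)-m|\le\delta$ w.o.p.} Fix $\ell$, and define $g_0=m$ and $g_{k+1}=\gamma_{n-k}(g_k)$ for $0\le k\le\ell$. By \eqref{eq:sce}, w.o.p.\ these points lie in a compact subset of $\C_+$ depending only on $\ell$, and they satisfy
\begin{equation}\label{eq:qve}
-1/g_k=E+\tfrac13(g_{k-1}+g_k+g_{k+1}),\qquad1\le k\le\ell,
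\end{equation}
up to $o(1)$. By compactness, it suffices to show that every exact solution in $\C_+$ with $g_0=m$ satisfies $|g_1-m|\le Ce^{-c\ell}$.

As in \cite{AEK}, we compare the equation with its imaginary part. Let $\phi_k=(\im g_k)^{1/2}$ and $d_k=|g_k-m|$. The imaginary part of \eqref{eq:qve} is $\phi_k^2/|g_k|^2=\frac13(\phi_{k-1}^2+\phi_k^2+\phi_{k+1}^2)$. It gives $|g_k|\le\sqrt3$ for $k\le\ell$, hence $1/|g_k|\le4$ for $1\le k<\ell$. It also gives the first of the inequalities
\[
\phi_{k-1}+\phi_{k+1}\le(3/|g_k|-1)\phi_k,\qquad d_{k-1}+d_{k+1}\ge(3/|g_k|-1+\eps_1)d_k.
\]
The second follows from \eqref{eq:angle} and the identity $(g_k-m)(3/(mg_k)-1)=(g_{k-1}-m)+(g_{k+1}-m)$. The Wronskian $J_k=d_{k+1}\phi_k-d_k\phi_{k+1}$ thus satisfies
\[
J_k-J_{k-1}\ge\eps_1d_k\phi_k\ge\tfrac{\eps_1}{11}d_k\phi_{k-1}\ge\tfrac{\eps_1}{11}J_{k-1},\qquad1\le k<\ell.
\]
Since $J_0=d_1\phi_0$ and $J_{\ell-1}\le C$, the claim follows.

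\emph{Step 2: contraction.} Let $r>0$ be small, let $|w-m|\le r$, and put $g=\gamma_{n+1}(w)$. By Step 1, w.o.p.\ the points $g$, $\gamma_n(g)$ and $\gamma_n(m)$ are within $Cr$ of $m$. The Schwarz--Pick lemma then gives $|\gamma_n(g)-\gamma_n(m)|\le(1+Cr)|g-m|$. Subtract $-1/m=E+m$ from \eqref{eq:sce} and use $a_{n+1}+b_{n+1}+c_{n+1}=1$:
\[
\Bigl(\frac1{mg}-a_{n+1}\Bigr)(g-m)-c_{n+1}\bigl(\gamma_n(g)-\gamma_n(m)\bigr)=b_{n+1}(w-m)+c_{n+1}(\gamma_n(m)-m)+O_\prec(W^{-1}).
\]
By \eqref{eq:angle}, the left-hand side has modulus at least $\frac13(1+\eps_1-Cr-o(1))|g-m|$. So we can fix $r>0$ and $\kappa<1$ such that
\begin{equation}\label{eq:contr}
|\gamma_{n+1}(w)-m|\le\kappa|w-m|+\kappa|\gamma_n(m)-m|+O_\prec(W^{-1}),\qquad|w-m|\le r.
\end{equation}
Iterating this about $\log^2n$ times at $w=m$ gives $\gamma_n(m)-m\prec W^{-1}$, and hence $\omega_n(m)-m\prec W^{-1}$. By \eqref{eq:stepb} and \eqref{eq:lead},
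\begin{equation}\label{eq:slow}
Y_{n+1}^x/Y_n^x=1+O_\prec(W^{-1/2}),\qquad x\le N_n.
\end{equation}
The rest of \eqref{eq:loc1} follows from \eqref{eq:stepc} and \eqref{eq:slow}.

\emph{Step 3: loss of dependence on $w$.} For $x,y\le N_n$, let $U_n=\sup_{|w-m|\le r}|G_n(w)_{xy}-(G_n)_{xy}|/\Psi_n^{xy}$. By \eqref{eq:lead}, $U_n\le C$. The Schwarz lemma gives $|G_n(w')_{xy}-(G_n)_{xy}|\le U_n\Psi_n^{xy}|w'-m|/r$ for $|w'-m|\le r$. By \eqref{eq:contr}, w.o.p.\ $|\omega_n(w)-m|\le\kappa|w-m|+o(1)$ on this disc. Combining these facts with \eqref{eq:stepb} and \eqref{eq:slow}, we obtain
\[
U_{n+1}\le(\kappa+o(1))U_n+O_\prec(W^{-1/2}).
\]
For old sites we can iterate at least $\log^2n$ times, so $U_n\prec W^{-1/2}$. The first two derivatives of $G_n(w)$ at $m$ are $b_nG_nP_nG_n$ and $2b_n^2G_nP_nG_nP_nG_n$. Cauchy's estimates now give \eqref{eq:loc2}.
\end{proof}

\subsection{Increments of the Green's function}
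For $x,y\le N_n$ write $\Delta_n^{xy}=(G_{n+1})_{xy}-(G_n)_{xy}$, and abbreviate $\chi=\chi(E)$.

\begin{proposition}\label{prop:inc}
There are events $\Xi_n\in\cF_n$, holding w.o.p., on which the following is true for all $x,y\le N_n$, with $\Delta=\Delta_n^{xy}$ and $\Psi=\Psi_n^{xy}$. First,
\begin{equation}\label{eq:inc1}
\Delta=O_*(W^{-1/2}\Psi).
\end{equation}
If $y$ is old at time $n$, then, with $o(1)$ uniform in $x,y$ and the realization,
\begin{equation}\label{eq:inc2}
\E_n|\Delta|^2=\frac{2\beta\chi+o(1)}W\Bigl(\Psi^2+\one_{\beta=1}\bigl((\im G_n)_{xy}\bigr)^2\Bigr).
\end{equation}
If both $x$ and $y$ are old, then
\begin{equation}\label{eq:inc3}
|\E_n\Delta|\le CW^{-7/5}\Psi,\qquad|\E_n\Delta^2|\le CW^{-7/5}\Psi^2.
\end{equation}
\end{proposition}

\begin{proof}
Let $\Xi_n$ be the part of $\Omega_n$ on which all the bounds of Lemma \ref{lem:local} hold as inequalities, with an extra factor $W^{0.05}$. We use \eqref{eq:master} with $w=w'=m$, $f=\delta_x$ and $h=\delta_y$. Thus $G=G_{n+1}$, $g=\gamma_{n+1}(m)$, $\bar u_i=(G_n)_{xi}$ and $v=G\delta_y$. Note that $|u|_n\le C\|u\|\le C|\delta_x|_n$, and so
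\begin{equation}\label{eq:usum}
\textstyle\sum_{i,j}|u_i|\le CW^{3/2}|\delta_x|_n.
\end{equation}
On $\Xi_n$, Lemma \ref{lem:step} and \eqref{eq:lead} give, for all $\cF_n$-measurable $f,h$,
\begin{equation}\label{eq:bil}
\ip f{(G-G_n)h}=O_*(W^{-1/2}|f|_n|h|_n),\qquad g-m=O_*(W^{-0.95}).
\end{equation}
This contains \eqref{eq:inc1}. If $y$ is old, then \eqref{eq:stepc}, \eqref{eq:loc1} and \eqref{eq:bil} imply
\begin{equation}\label{eq:small1}
|v_i|+|v_j|=O_*(W^{-0.45}|\delta_y|_n),\qquad|G_{ii}-m|+|G_{ij}|+|G_{ji}|=O_*(W^{-0.45}).
\end{equation}
If $x$ is old too, then
\begin{equation}\label{eq:small2}
\ip uv=O_*(W^{-0.45}\Psi),\qquad\ip u{GP_{n+1}v}=O_*(W^{-0.45}\Psi).
\end{equation}
The first bound follows from \eqref{eq:bil} and \eqref{eq:loc2}. For the second, let $\Gamma(w)=\ip u{G_n(w)\delta_y}$. This function is $O(\Psi)$ near $m$, and $\Gamma'(m)=b_n(G_nP_nG_nP_nG_n)_{xy}$. Differentiating \eqref{eq:stepb} at $w=m$ gives
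\[
b_{n+1}\ip u{GP_{n+1}v}=\Gamma'(\omega_n(m))\,\omega_n'(m)+O_*(W^{-1/2}\Psi).
\]
Since $|\omega_n'(m)|\le C$, the bound follows from \eqref{eq:loc1} and \eqref{eq:loc2}.

\emph{The mean.} Let $x,y$ be old and take $F=1$. By \eqref{eq:bil} and \eqref{eq:small2}, the first expectation on the right of \eqref{eq:master} is $O(W^{-7/5}\Psi)$. For $\cR(1)$ we use the full expansion \eqref{eq:cum}. The only term of $\zeta\partial_\zeta^3v_j$ without a factor $G_{ij}$ or $G_{ji}$ is $-6G_{jj}^2G_{ii}v_i$. So \eqref{eq:small1} gives
\[
\zeta\partial_\zeta^3v_j=-6mG_{jj}^2v_i+O_*(W^{-0.9}|\delta_y|_n),\qquad\partial_\zeta^4v_j=O_*(W^{-0.45}|\delta_y|_n).
\]
With \eqref{eq:usum}, we get $|\cR(1)|\le CW^{-1}\E_n|\ip uv|+CW^{-7/5}\Psi\le CW^{-7/5}\Psi$.

\emph{The second moments.} Let $y$ be old and take $F\in\{\Delta,\bar\Delta\}$. The first expectation on the right of \eqref{eq:master} is $O(W^{-1.45}\Psi^2)$ by \eqref{eq:bil}. For $k\ge1$, each term of $\partial_\zeta^k\Delta$ contains one of $G_{xi},G_{xj}$ and one of $v_i,v_j$. Hence $\partial_\zeta^kF=O_*(W^{-0.45}\Psi)$ for $0\le k\le3$. By \eqref{eq:rem}, \eqref{eq:usum} and \eqref{eq:small1}, $\cR(F)=O(W^{-7/5}\Psi^2)$. Up to errors of this size, \eqref{eq:der} therefore gives
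\begin{align*}
\E_n\Delta^2&=s_n\E_n\bigl[(G_nP_nG)_{xy}(GP_{n+1}G)_{xy}+\one_{\beta=1}(G_nP_nG)_{xx}(GP_{n+1}G)_{yy}\bigr],\\
\E_n|\Delta|^2&=s_n\E_n\bigl[(G_nP_nG^*)_{xx}(G^*P_{n+1}G)_{yy}+\one_{\beta=1}(G_nP_nG^*)_{xy}(G^*P_{n+1}G)_{xy}\bigr].
\end{align*}
If $x$ is old, the first factors in the first line are controlled by \eqref{eq:small2} for the pairs $(x,y)$ and $(x,x)$. The second factors are controlled by Lemma \ref{lem:gap}. This proves \eqref{eq:inc3}.

In the second line, \eqref{eq:bil} lets us replace $G_nP_nG^*$ by $G_nP_nG_n^*=\im G_n/(b_n\im m)$. Also $G^*P_{n+1}G=\im G/(b_{n+1}\im m)$, and here \eqref{eq:bil} lets us replace $\im G$ by $\im G_n$. These replacements cost $O(W^{-3/2}\Psi^2)$. Finally,
\[
\frac{s_n}{b_nb_{n+1}(\im m)^2}=\frac{12+o(1)}{(4-E^2)W}=\frac{2\beta\chi+o(1)}W,
\]
which proves \eqref{eq:inc2}.
\end{proof}

We record two consequences, both valid on $\Xi_n$. If $y$ is old, then $t_n:=Y_{n+1}^y/Y_n^y-1=\im\Delta_n^{yy}/Y_n^y$ satisfies
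\begin{equation}\label{eq:t}
\E_nt_n=O(W_n^{-7/5}),\qquad\E_nt_n^2=(2\chi+o(1))/W_n,\qquad t_n=O_*(W_n^{-1/2})
\end{equation}
in both symmetry classes. Next, for $x,y\le N_k$ and all $n\ge k$,
\begin{equation}\label{eq:drift}
|\E_n\Delta|\le\eps_{n,k}\Psi,\qquad|\E_n\Delta^2|\le\eps_{n,k}\Psi^2,\qquad\eps_{n,k}:=CW_n^{-7/5}+CW_n^{-1/2}\one_{n<k+\log^2n}.
\end{equation}
With $R_{k,l}:=\sum_{k\le n<l}W_n^{-1}$, we have $\sum_{k\le n<l}\eps_{n,k}\le k^{-c}(1+R_{k,l})$ for some $c>0$.

\subsection{The Green's function in infinite volume}

\begin{lemma}\label{lem:short}
For $x,y\le N_k$, $k<l\le\infty$ and $\delta\in(0,1/2]$,
\[
\P\Bigl(\sup_{k\le n\le l}|(G_n)_{xy}-(G_k)_{xy}|\ge\delta\Psi_k^{xy}\Bigr)\le C\delta^{-2}(R_{k,l}+k^{-c}).
\]
\end{lemma}

\begin{proof}
We may assume $R_{k,l}\le1$. Stop at the first $n\ge k$ at which $\Xi_n$ fails, $Y_n^x>2Y_k^x$, or $Y_n^y>2Y_k^y$. Consider the stopped entries $(x,x)$, $(y,y)$ and $(x,y)$, each divided by its $\Psi_k$. Up to time $l$, each has total drift $O(k^{-c})$ and total conditional variance $O(R_{k,l})$. Doob's inequality bounds the probability that one of them moves by $\delta$. If none does, stopping can only be caused by the failure of some $\Xi_n$, which has probability $O(k^{-D})$.
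\end{proof}

\begin{lemma}\label{lem:limit}
Almost surely, $(G_\infty)_{xy}:=\lim_n(G_n)_{xy}$ exists for all $x,y$. If $R_\infty<\infty$, then almost surely $\im(G_\infty)_{yy}>0$ for all $y$, and the matrix $\im G_\infty$ has infinite rank. If $R_\infty=\infty$, then almost surely
\begin{equation}\label{eq:rate}
Y_n^y=e^{-(\chi+o(1))R_n},\qquad|(G_n)_{xy}-(G_\infty)_{xy}|\le e^{-(\chi+o(1))R_n}.
\end{equation}
\end{lemma}

\begin{proof}
Almost surely, $\Xi_n$ holds and $|t_n|\le W_n^{-1/3}$ for all large $n$. Hence $\log(1+t_n)=t_n-(\frac12+o(1))t_n^2$. By \eqref{eq:t}, the martingales with increments $\one_{\Xi_n}(t_n-\E_nt_n)$ and $\one_{\Xi_n}(t_n^2-\E_nt_n^2)$ have conditional variances $O(W_n^{-1})$ per step. They converge if $R_\infty<\infty$, and are $o(R_n)$ otherwise. So $\log Y_n^y$ has a finite limit in the first case, and equals $-(\chi+o(1))R_n$ in the second.

In both cases, let $0<\chi'<\chi$. By Proposition \ref{prop:inc}, the conditional means and variances of $e^{\chi'R_n}\Delta_n^{xy}$ are almost surely summable. So $\sum_ne^{\chi'R_n}\Delta_n^{xy}$ converges almost surely. Summation by parts gives the convergence of $(G_n)_{xy}$ and the rate in \eqref{eq:rate}.

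Finally, let $R_\infty<\infty$, fix $r$, and choose $r$ sites in $I_k$. By \eqref{eq:loc1} and Lemma \ref{lem:short} with $l=\infty$, the restriction of $G_\infty$ to these sites tends in probability to $m$ times the identity as $k\to\infty$. Hence $\im G_\infty$ has rank at least $r$ almost surely.
\end{proof}

For the rest of this section we assume the hypotheses of Theorem \ref{thm:edge}. Fix $y$, and write $\theta=\theta(E)$ and $\psi(x)=(G_\infty)_{xy}$. Then $(H-E)\psi=\delta_y$ entrywise, and $\psi(y)$ is real. The next two lemmas show that $|\psi(x)|^2$ is roughly $Y_k^y$ for $x\in I_k$.

\begin{lemma}[Upper bound]\label{lem:upper}
Let $M(x)=\sup\{|(G_n)_{xy}|^2+|(G_n)_{yx}|^2:N_n\ge\max(x,y)\}$. For every $\eps\in(0,\chi/2)$, almost surely
\[
\sum_kN_k^{-1-\eps}e^{(\chi-2\eps)R_k}\sum_{x\in I_k}M(x)<\infty.
\]
\end{lemma}

\begin{proof}
Fix a large $k_0$. Let $T$ be the first $n\ge k_0$ at which $\Xi_n$ fails or $Y_n^y>e^{-(\chi-\eps)R_n}$. By \eqref{eq:rate}, $\P(T=\infty)\to1$ as $k_0\to\infty$. Let $x\in I_k$ with $k\ge k_0$. Since $Y_k^x\le C$, iterating \eqref{eq:drift} gives $\E[Y_n^x;T>n]\le Ce^{\eps R_n}$ for $n\ge k$. Consequently,
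\[
\E[(\Psi_n^{xy})^2;T>n]\le Ce^{-(\chi-2\eps)R_n}.
\]
Also $|(G_k)_{xy}|^2+|(G_k)_{yx}|^2\le CY_k^y$ by \eqref{eq:ward}. Split the stopped increments of $(G_n)_{xy}$ and $(G_n)_{yx}$ into martingale and drift parts. Apply Doob's inequality to the former and Minkowski's inequality to the latter. Since $\sum_{n\ge k}(W_n^{-1}+\eps_{n,k})e^{-aR_n}\le C_ae^{-aR_k}$ for $a>0$, we obtain
\[
\E[M(x);T=\infty]\le Ce^{-(\chi-2\eps)R_k}.
\]
The lemma follows because $\sum_kW_kN_k^{-1-\eps}<\infty$.
\end{proof}

If $\tau<\infty$, then $\alpha\ge1$, while $R_\infty=\infty$ forces $\alpha\le1$. In this case, therefore, $W_n=n^{1+o(1)}$, $N_n=n^{2+o(1)}$, and $\sum_{n\ge k}\eps_{n,k}\le k^{-1/3}$.

\begin{lemma}[Lower bound]\label{lem:lower}
Let $\tau<\infty$ and $\eps\in(0,1/10)$. For all large $k$ and all $x\in I_k$,
\[
\P\bigl(|\psi(x)|^2\le k^{-2\eps}Y_k^y\bigr)\le(\log k)^{-1/2}.
\]
\end{lemma}

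\begin{proof}
Put $L=\log k$. For $n\ge k$, let $Z_n=(G_n)_{xy}/(Y_k^y)^{1/2}$ and $\Phi_n=\Psi_n^{xy}/(Y_k^y)^{1/2}$. We show that $Z_n$ behaves like a planar Brownian motion run for a moderate time, which is unlikely to end very near the origin.

\emph{The total variance is not large.} Let $T$ be the first $n\ge k$ at which $\Xi_n$ fails or one of the following holds:
\[
Y_n^x>L,\qquad Y_n^y>LY_k^y,\qquad\textstyle\sum_{l=k}^nY_l^y/W_l>L^2Y_k^y.
\]
Until some $\Xi_n$ fails, $Y_n^x$ and $Y_n^y$ become nonnegative supermartingales after division by $\prod_{k\le l<n}(1+\eps_{l,k})\le2$. So the first two alternatives have probability $O(1/L)$. By \eqref{eq:t} and the inequality $\sqrt{1+t}\le1+t/2-t^2/8+t^3/16$, we have $\E_n(Y_{n+1}^y)^{1/2}\le(1-c/W_n)(Y_n^y)^{1/2}$ on $\Xi_n$. Hence $\sum_{n\ge k}(Y_n^y/Y_k^y)^{1/2}/W_n$, stopped when $\Xi_n$ fails, has bounded mean. It exceeds $L$ with probability $O(1/L)$. Altogether, $\P(T<\infty)\le C/L$.

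For $n<T$ we have $\Phi_n\le L$, and $\sum_{k\le n<T}\Phi_n^2/W_n\le L^3$. Since $|Z_k|\le C$, Doob's inequality gives
\begin{equation}\label{eq:Zsup}
\E\sup_n|Z_{n\wedge T}|^2\le CL^3.
\end{equation}

\emph{The process leaves the origin.} Let $T_1$ be the first $n\ge k$ with $|Z_n|\ge1/L$. Choose $l$ with $1/L\le R_{k,l}\le2/L$. Let $T_2$ be the first $n\ge k$ at which $\Xi_n$ fails or $\Phi_n\notin[c_0,1/c_0]$. By \eqref{eq:loc1} and Lemma \ref{lem:short}, $\P(T_2\le l)\le C/L$ for a suitable $c_0>0$. For $k\le n<T_3:=T_1\wedge T_2\wedge l$, the bounds \eqref{eq:inc2} and \eqref{eq:drift} give
\[
\E_n|Z_{n+1}|^2-|Z_n|^2\ge c/W_n-C\eps_{n,k}.
\]
On the other hand, $|Z_{T_3}|^2-|Z_k|^2\le(1/L+\max_{k\le n<T_3}|Z_{n+1}-Z_n|)^2$. The maximum has fourth moment at most $C\sum_{n\ge k}W_n^{-2}\le k^{-1/2}$. Taking expectations, we find $cL^{-1}\P(T_3=l)\le CL^{-2}$. Therefore $\P(T_1=\infty)\le C/L$.

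\emph{The process does not come back.} Let $\delta=k^{-\eps}$ and $\phi(z)=\log(|z|^2+\delta^2)$. This function is subharmonic, and its derivatives of orders one to three are $O(\delta^{-3})$. Taylor's formula, \eqref{eq:inc1} and \eqref{eq:drift} give
\[
\E_n\phi(Z_{n+1})-\phi(Z_n)\ge-C(L/\delta)^3\eps_{n,k},\qquad k\le n<T.
\]
These errors sum to $o(1)$. Let $\mathcal A=\{T_1<T\}$ and $Z_T=\lim_nZ_{n\wedge T}$. Optional stopping, justified by \eqref{eq:Zsup}, yields $\E[\phi(Z_T);\mathcal A]\ge-2\log L-1$. By \eqref{eq:Zsup} and Jensen's inequality, $\E\phi(Z_T)_+\le C\log L$. Since $\phi(z)\le-\eps L$ for $|z|\le\delta$, we conclude that
\[
\P(\mathcal A,\ |Z_T|\le\delta)\le C(\log L)/(\eps L).
\]
Outside an event of probability $O(1/L)$, we have $T_1<T=\infty$ and $Z_T=\psi(x)/(Y_k^y)^{1/2}$. This proves the lemma.
\end{proof}

\begin{proposition}\label{prop:psi}
If $\theta>1$, then almost surely $\psi$ satisfies \eqref{eq:decay}. If $\theta<1$, then almost surely
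\begin{equation}\label{eq:growth}
\sum_{x\le N}|\psi(x)|^2=N^{1-\theta+o(1)},\qquad\|G_n\delta_y\|\,\|G_n^*\delta_y\|\le N_n^{1-\theta+o(1)}.
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:upper}, the sum of $M(x)$ over any set of blocks is at most a random constant times the supremum of $N_k^{1+\eps}e^{-(\chi-2\eps)R_k}$ over those blocks. Since $R_k/\log N_k\to\tau$ and $\eps$ is arbitrary, this gives all the upper bounds.

For the lower bounds, suppose first that $\tau<\infty$, and let $n_j=\lceil\exp(e^{\sqrt j})\rceil$. By Markov's inequality, the probability that the event of Lemma \ref{lem:lower} occurs for more than half of the sites in $(N_{n_j},N_{2n_j}]$ is at most $2e^{-\sqrt j/2}$. This is summable, and $Y_k^y=k^{-2\theta+o(1)}$ by \eqref{eq:rate}. Hence almost surely
\[
\sum_{N_{n_j}<x\le N_{2n_j}}|\psi(x)|^2\ge n_j^{2-2\theta-o(1)}.
\]
Since $\log n_{j+1}/\log n_j\to1$, both lower bounds follow by monotonicity.

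Now let $\tau=\infty$. The first $N_n$ rows of $(H-E)\psi=\delta_y$ give
\[
\psi(y)=(G_n)_{yy}-\ip{P_nG_n^*\delta_y}{(b_nm+B_n)\psi}.
\]
Taking imaginary parts and using \eqref{eq:ward}, we get $Y_n^y\le C(1+\|H\|)^2\|Q_n\psi\|^2$. This suffices, by \eqref{eq:rate}, because $N_n=e^{o(R_n)}$.
\end{proof}

\section{Proof of Theorems \ref{thm:ac} and \ref{thm:edge}}\label{sec:proof}

We now let the energy vary. By Fubini's theorem, almost surely the conclusions of Lemma \ref{lem:limit} and Proposition \ref{prop:psi} hold for all $y$ and Lebesgue-almost every $E\in(-2,2)$. For $z\in\C_+$, define
\[
\sG(z)=(H-z)^{-1},\qquad\sG_n(z)=(H_n-z-b_nm_{\rm sc}(z)P_n)^{-1}.
\]
For all but finitely many $E\in(-2,2)$, the boundary value $\sG_n(E+\ii0)$ is the matrix $G_n$ at energy $E$. We first identify the limit found in Section \ref{sec:prelim}.

\begin{lemma}\label{lem:bv}
Almost surely, for almost every $E\in(-2,2)$ and all $x,y$, we have $\sG(E+\ii0)_{xy}=(G_\infty)_{xy}$. Under the hypotheses of Theorem \ref{thm:edge}, almost every $E$ with $0<\theta(E)<1$ also satisfies
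\begin{equation}\label{eq:holder}
|\sG(E+\ii\eta)_{yy}-\sG(E+\ii0)_{yy}|\le\eta^{\theta(E)-o(1)}\qquad(\eta\downarrow0).
\end{equation}
\end{lemma}

\begin{proof}
The operators $H_n-b_nm_{\rm sc}(z)P_n$, extended by zero, converge strongly to $H$, and $\|\sG_n(z)\|\le1/\im z$. Hence $\sG_n(z)\to\sG(z)$ entrywise. For finitely supported $f$, the analytic functions $\Theta_n=(\ip f{\sG_nf}+\ii)^{-1}$ are bounded by one and converge pointwise to $\Theta=(\ip f{\sG f}+\ii)^{-1}$. Poisson kernels span a dense subspace of $L^1(\R)$, so the boundary values converge weak-$*$ in $L^\infty(\R)$. On $(-2,2)$ they also converge almost everywhere, by Lemma \ref{lem:limit}. The two limits must agree, and polarization gives the first claim.

Now take $f=\delta_y$. For rational $t>0$ and $k\ge1$, let $X_{t,k}$ be the set of $E\in(-2,2)$ such that $|\Theta_n-\Theta|(E+\ii0)\le N_n^{-t}$ for all $n\ge k$. By \eqref{eq:rate}, almost every $E$ with $\theta(E)>t$ is a density point of some $X_{t,k}$. The harmonic measure of this set seen from $z=E+\ii\eta$ then tends to one. Let $n$ be the least index with $N_n\ge1/\eta$. The two-constants theorem gives $|\Theta_n(z)-\Theta(z)|\le2N_n^{-t(1-o(1))}$. Since $\Theta(z)\to\Theta(E+\ii0)\ne0$,
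\[
|\sG_n(z)_{yy}-\sG(z)_{yy}|\le\eta^{t-o(1)}.
\]
Next, $U:=G_n^{-1}-\sG_n(z)^{-1}$ has norm $O(\eta)$, and $\sG_n(z)=G_n+G_n(U+U\sG_n(z)U)G_n$. So \eqref{eq:growth} gives
\[
|\sG_n(z)_{yy}-(G_n)_{yy}|\le C\eta\|G_n\delta_y\|\,\|G_n^*\delta_y\|\le\eta^{\theta(E)-o(1)}.
\]
Combine the last two bounds with \eqref{eq:rate}, and let $t\uparrow\theta(E)$.
\end{proof}

Fix $y$, and put
\[
F(z)=\sG(z)_{yy},\qquad\Sigma(z)=H_{yy}-1/F(z),\qquad\varphi_z=\sG(z)\delta_y/F(z).
\]
By the Schur complement formula, neither $\Sigma$ nor $\varphi_z$ depends on $H_{yy}$. For almost every $E$, the limit $F(E+\ii0)$ is finite and nonzero. We use two further standard facts; see \cite{SW,Pol,AW}.
\begin{enumerate}
\item[(A)] \emph{Spectral averaging.} The integral of $\mu_y$ over all real values of $H_{yy}$ is Lebesgue measure. Since $H_{yy}$ has a density, a random Lebesgue null set that does not depend on $H_{yy}$ is almost surely $\mu_y$-null.
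\item[(B)] \emph{Boundary behavior on the singular part.} For $\mu_y^{\rm sing}$-almost every $E$, we have $|F(E+\ii\eta)|\to\infty$, so that $\Sigma(E+\ii0)=H_{yy}$. For the same $E$, Poltoratski's theorem gives $\varphi_{E+\ii0}(x)=(\mathrm d\mu_{xy}/\mathrm d\mu_y)(E)$, where $\mu_{xy}(J)=\ip{\delta_x}{\one_J(H)\delta_y}$.
\end{enumerate}
By (A), the points $\pm2$ and $\pm E_c$ almost surely carry no spectral mass.

\begin{proof}[Proof of Theorem \ref{thm:ac}]
Let $R_\infty=\infty$. By Lemmas \ref{lem:limit} and \ref{lem:bv}, $\im F(E+\ii0)=0$ almost everywhere in $(-2,2)$. Together with Lemma \ref{lem:ess}, this shows that every $\mu_y$ is singular.

Let $R_\infty<\infty$. The same lemmas give $\im\Sigma(E+\ii0)>0$ almost everywhere in $(-2,2)$. By (A), this holds $\mu_y$-almost everywhere in $(-2,2)$. By (B), $\mu_y$ has no singular part there. The multiplicity at almost every $E$ is the rank of the matrix of densities $\pi^{-1}\im\sG(E+\ii0)$, which is infinite by Lemma \ref{lem:limit}.
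\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:edge}]
By Theorem \ref{thm:ac}, each $\mu_y$ is singular. For almost every $E\in(-2,2)$, Lemma \ref{lem:bv} shows that the entrywise limit $\varphi_E:=\varphi_{E+\ii0}$ is a nonzero multiple of $\psi$.

\emph{Point spectrum.} If $E_c<|E|<2$, then $\theta(E)>1$. By Proposition \ref{prop:psi} and (A), for $\mu_y$-almost every such $E$, the vector $\varphi_E$ exists and satisfies \eqref{eq:decay}. In particular it lies in $\ell^2$. Moreover $\varphi_E(y)=1$, and $(H-z)\varphi_z=\delta_y/F(z)$ tends to zero by (B). So $\varphi_E$ is an eigenfunction. Hence $\mu_y$ is carried by eigenvalues in this region, for every $y$. Outside $[-2,2]$ the spectrum is discrete.

A multiple eigenvalue has, for each $y$, an eigenfunction that vanishes at $y$. It is then an eigenvalue of the minor of $H$ obtained by deleting $y$. The eigenvalues of this minor form a countable set that does not depend on $H_{yy}$, and this set is $\mu_y$-null by (A). An eigenvalue cannot be null for all the measures $\mu_y$, so all eigenvalues are simple. Every eigenfunction with $E_c<|E|<2$ is therefore a multiple of one of the vectors $\varphi_E$ above. This proves (ii).

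\emph{Lower bound on the dimension.} We have $\int\sum_{x\le N}\im\sG(E+\ii/N)_{xx}\,\mathrm dE=\pi N$. Summing over $N\in\{2,4,8,\dots\}$ with weights $1/(N\log^2N)$, we see that for almost every $E$,
\[
\sum_{x\le N}\im\sG(E+\ii/N)_{xx}=O(N\log^2N)\qquad\text{along dyadic }N.
\]
Changing $H_{yy}$ changes $\sG(E+\ii/N)$ by an operator of rank one and norm at most $2N$. So this property does not depend on $H_{yy}$, and by (A) it holds $\mu_y$-almost everywhere.

Write $J_N(E)=[E-1/N,E+1/N]$. For rational $t>0$ and $k\ge2$, let $X'_{t,k}$ be the set of $E$ such that, for all dyadic $N\ge k$,
\[
\sum_{x\le N}|\varphi_E(x)|^2\ge N^t,\qquad\sum_{x\le N}\mu_x(J_N(E))\le\log^3N.
\]
By the previous paragraph, \eqref{eq:growth} and (A), $\mu_y$-almost every $E\in(-E_c,E_c)$ with $1-\theta(E)>t$ belongs to some $X'_{t,k}$. By (B) and the Cauchy--Schwarz inequality, $|\varphi_E(x)|^2\,\mathrm d\mu_y(E)\le\mathrm d\mu_x(E)$. Hence, for $E\in X'_{t,k}$ and dyadic $N\ge k$,
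\[
N^t\mu_y(J_N(E)\cap X'_{t,k})\le\sum_{x\le N}\mu_x(J_N(E))\le\log^3N.
\]
By the Besicovitch density theorem, $\mu_y(J_N(E)\cap X'_{t,k})/\mu_y(J_N(E))\to1$ for $\mu_y$-almost every $E\in X'_{t,k}$. We conclude that for $\mu_y$-almost every $E\in(-E_c,E_c)$,
\begin{equation}\label{eq:mass}
\mu_y([E-\eta,E+\eta])\le\eta^{1-\theta(E)-o(1)}.
\end{equation}
In particular $\mu_y$ has no atoms in this interval, and the spectrum there is purely singular continuous.

\emph{Upper bound on the dimension.} A finite measure on $\R$ has upper local dimension at most one almost everywhere with respect to itself. This settles the case $\tau=0$. Let $\tau>0$. For almost every $E\in(-E_c,E_c)$, the bound \eqref{eq:holder} gives $|\Sigma(E+\ii\eta)-\Sigma(E+\ii0)|\le\eta^{\theta-o(1)}$, where $\theta=\theta(E)>0$. By (A), this also holds $\mu_y$-almost everywhere in the interval. By (B), it then says that $|F(E+\ii\eta)|\ge\eta^{-\theta+o(1)}$.

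Fix $\eps\in(0,1)$ and put $\rho=\eta^{1-\eps}$. A dyadic decomposition and \eqref{eq:mass} give
\[
|F(E+\ii\eta)|\le\frac{\mu_y([E-\rho,E+\rho])}\eta+\int_{|s-E|>\rho}\frac{\mathrm d\mu_y(s)}{|s-E|}\le\frac{\mu_y([E-\rho,E+\rho])}\eta+\eta^{-(1-\eps)\theta-o(1)}.
\]
The last term is negligible compared with $\eta^{-\theta+o(1)}$. Hence $\mu_y([E-\rho,E+\rho])\ge\rho^{(1-\theta)/(1-\eps)+o(1)}$. Letting $\eps\downarrow0$ and using \eqref{eq:mass}, we obtain \eqref{eq:dim}.
\end{proof}

\section{Open Problems}\label{sec:open}
The following questions are not settled by our arguments.
\begin{enumerate}
\item {\bf Singular entries and general profiles.} The density of the entries is used in Lemma \ref{lem:gap} and in spectral averaging. The block structure is what allows Ward's identity to determine the variance in \eqref{eq:inc2}. We expect the same phase diagram for random signs and for the profile $|x-y|\le W(x)$, with the constant in $\chi$ depending on the profile.

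\item {\bf Behavior near the mobility edge.} By \eqref{eq:t}, $\log(N_nY_n^y)$ resembles a Brownian motion in the time $\log N_n$, with drift $1-\theta(E)$. For $W_n=\lceil\lambda n\rceil$, this suggests that a $\mu_y$-typical eigenfunction with energy just above $E_c$ is centered at a site whose logarithm is of order $(E-E_c)^{-2}$. It would be interesting to prove this.

\item {\bf Local statistics of finite sections.} When $N_n/W_n^2\to\tau\in(0,\infty)$, does the local eigenvalue process of $H_n$ converge? If so, how is the limit related to the critical process of \cite{GR}, and does it detect the mobility edge?

\item {\bf Recurrent variance profiles.} Theorem \ref{thm:ac} identifies absence of absolutely continuous spectrum with recurrence, in both symmetry classes. Does recurrence imply singular spectrum for complex Hermitian band matrices on more general graphs, such as $\Z^2$? There, the analogue of \eqref{eq:inc2} involves the overlap of $|(G_n)_{xy}|^2$ and $|(G_n)_{yx}|^2$ along a boundary consisting of many blocks. Ward's identity does not bound this overlap from below.
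\end{enumerate}

\end{document}
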